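\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\CIc}{{\mathcal C}^\infty_{\rm c}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bl}{{\mathbf l}}
\newcommand{\br}{{\mathbf r}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\sll}{{\mathsf l}}
\newcommand{\st}{{\mathsf t}}
\newcommand{\sss}{{\mathsf s}}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\Res}{\operatorname{Res}}
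\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cv}{\operatorname{c.v.}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Generic fractal lower bounds for resonances]
{Generic fractal lower bounds on the density of semiclassical resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a Riemannian surface which, outside a relatively compact open set $X_0$, is isometric to $\{x\in\RR^2:|x|\ge R_0\}$, and let $V\in\CIc(X_0;\RR)$. We consider the self-adjoint operators
\[
P=P_q(h)=-h^2\Delta+V-1+\Op(q),\qquad p=|\xi|^2+V-1+q .
\]
The symbol $q$ is independent of $h$. It belongs to the Fr\'echet space $\cQ$ of real smooth functions on $T^*X$ which vanish over $X\setminus X_0$ and are Schwartz in the fibres; the quantization is fixed in \S\ref{s:res}. The resonances of $P$ are the poles of the continuation of $(P-z)^{-1}$ from $\Im z>0$. We count them with multiplicity and put
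\[
N_q(\gamma,h)=|\Res(P_q(h))\cap D(0,\gamma h)|,\qquad
\nu_q(\gamma)=\limsup_{h\to0}\frac{\log N_q(\gamma,h)}{\log(1/h)} .
\]

Let $K$ be the trapped set, that is, the union of the bounded trajectories of $H_p$ in $p^{-1}(0)$. Suppose that $dp\ne0$ on $p^{-1}(0)$ and that $K$ is hyperbolic, of Minkowski dimension $2\nu_0+1$. The main theorem of Sj\"ostrand and Zworski \cite[Theorem 3]{SZ} gives $N_q(\gamma,h)=\Oo(h^{-\nu})$ for all $\nu>\nu_0$, so that
\begin{equation}\label{eq:upper}
\nu_q(\gamma)\le\nu_0\quad\text{for every }\gamma>0 .
\end{equation}
The fractal Weyl conjecture, \cite{LSZ}, \cite[Conjecture 5]{Zw2}, predicts that this bound is attained when $\gamma$ is large. We prove that for generic $q$, and for $\gamma$ above an explicit threshold, \eqref{eq:upper} is an equality.

Fractal upper bounds go back to Sj\"ostrand \cite{Sj1}. After \cite{SZ} they were extended to obstacles by Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ2}, who also gave a second proof of \eqref{eq:upper} for topologically one dimensional $K$, and to asymptotically hyperbolic manifolds by Datchev and Dyatlov \cite{DD}. Smaller exponents are known at depths less than half of the classical escape rate $\gamma_{\rm cl}$. See Naud \cite{Na}, Dyatlov \cite{Dy}, Cunningham \cite{Cu} and Soares \cite{So} for hyperbolic surfaces, and Vacossin \cite{Va} for obstacles and potentials in the plane.

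Much less is known from below. Trace formul\ae\ give lower bounds in strips which are at most linear in the frequency \cite{GZ}, \cite{Sc}; in our scaling that is a bounded number of resonances per disc. Jakobson and Naud \cite{JN} found explicit strips with infinitely many resonances on hyperbolic surfaces. A fractal law was proved by Nonnenmacher and Zworski \cite{NZ1} for the Walsh model of an open baker's map, which is not a Fourier integral operator. To our knowledge, no operator with a fractal hyperbolic trapped set was known to satisfy $\nu_q(\gamma)>0$.

Our assumptions on the flow are the following:
\begin{equation}\label{eq:dyn}
\begin{gathered}
dp\neq0\text{ on }p^{-1}(0);\quad K\text{ is hyperbolic and topologically one dimensional;}\\
\text{the flow on }K\text{ is transitive, and }K\text{ is not a single closed orbit.}
\end{gathered}
\end{equation}
By structural stability they define an open subset of $\cQ$. The standard example is $q=0$ with a three bump potential \cite[Appendix c]{Sj1}. For an ergodic invariant probability measure $\mu$ on $K$, we write $\cH(\mu)$ for its entropy and $\lambda(\mu)$ for its positive Lyapunov exponent. Generically, each such measure contributes its own share of resonances.

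\begin{thm}\label{t:1}
There is a dense $G_\delta$ set ${\mathcal R}\subset\cQ$ with the following property. If $q\in{\mathcal R}$ satisfies \eqref{eq:dyn}, and $\mu$ is an ergodic measure on $K$ with $\cH(\mu)>0$, then
\[
\gamma>\frac{\lambda(\mu)-\cH(\mu)}2\quad\Longrightarrow\quad
\nu_q(\gamma)\ge\frac{\cH(\mu)}{\lambda(\mu)} .
\]
\end{thm}

The minimum of $\lambda(\mu)-\cH(\mu)$ is $\gamma_{\rm cl}$, and it is attained at a measure of positive entropy. Hence $\nu_q(\gamma)>0$ for all $\gamma>\gamma_{\rm cl}/2$. In particular a generic operator has no spectral gap larger than $\gamma_{\rm cl}/2$, the value conjectured for hyperbolic surfaces in \cite{JN}.

Let $\mu_*$ be the measure which maximizes $\cH/\lambda$. Our main result is

\begin{thm}\label{t:2}
Suppose that $q\in{\mathcal R}$ satisfies \eqref{eq:dyn}, and let $2\nu_0+1$ be the dimension of $K$. Then $0<\nu_0<1$, and for every $\gamma>\frac12(1-\nu_0)\lambda(\mu_*)$,
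\[
\limsup_{h\to0}\frac{\log|\Res(P_q(h))\cap D(0,\gamma h)|}{\log(1/h)}=\nu_0 .
\]
\end{thm}

This falls short of the full conjecture in three ways. It concerns generic operators in dimension two, not a prescribed one. The perturbations $q$ are symbols, as allowed in \cite{SZ}, and we do not prove that potentials suffice. Finally, it determines the exponent along a sequence of $h$'s, and does not give $N_q\ge h^{-\nu_0}/C$.

Several ideas are borrowed. Generic lower bounds based on subharmonicity and Baire's theorem are due to Christiansen and Hislop \cite{Ch}, \cite{CH}, who studied the global counting function. Sj\"ostrand \cite{Sj2} used small perturbations to obtain Weyl laws for resonances in a different regime. We use the monodromy operators of \cite{SZ1}, \cite{NSZ1}, the propagation of Lagrangian states for logarithmic times as in \cite{An}, \cite{NZ2}, and Katok's approximation of measures by horseshoes \cite{Ka}. Averaging over the frequency appears in \cite{JN}, and random phases on cylinders in \cite{Go}. The action differences in \S\ref{s:sv} are those of Sieber and Richter \cite{SR}.

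\section{Outline of the proof}

We approximate any $q$ satisfying \eqref{eq:dyn} by symbols which have many resonances for one small value of $h$. Baire's theorem then gives Theorem \ref{t:1}.

Compress the resolvent to a finite matrix, and expand it in a disc of radius $rh$ centred at a point $i\alpha h$ of the upper half-plane. In \S\ref{s:taylor} we show that if the $m$-th Taylor coefficient has $N_0$ singular values larger than $h^{-M}$, then a self-adjoint perturbation of norm $\Oo(h^M)$ produces about $N_0/m$ resonances in a slightly larger disc. The symbol of this perturbation oscillates on the scale $h$, so it is small in a given seminorm only when $M$ is large. The radius $r$ must not depend on $M$. Since the $m$-th coefficient describes propagation for the time $t\approx m/r$, we have to follow waves for arbitrarily large multiples of $\log(1/h)$.

For that we add, in \S\ref{s:abs}, an operator of size $h^{1-o(1)}$ which lives in one flow box. Its anti-self-adjoint part absorbs everything except a selected family of about $e^{\cH t}$ trajectories. Its self-adjoint part gives them random phases. The absorption is only a tool, and it is removed afterwards by subharmonicity.

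The Taylor coefficient is now an explicit sum over the selected trajectories. Each has amplitude about $e^{(r-\alpha-\lambda/2)t}$, so the sum grows with $t$ when $r-\alpha>(\lambda-\cH)/2$. In \S\ref{s:sv} a fourth moment estimate shows that the growth is shared by about $h^{-\cH/\lambda}$ singular values. This step uses a lower bound for the area enclosed by two stable and two unstable curves, and it is where dimension two is essential.

\section{Preliminaries}

We use the standard calculus of semiclassical pseudodifferential and Fourier integral operators \cite{Zw1}. The singular values of a matrix $G$ are $s_1(G)\ge s_2(G)\ge\cdots$, so that $\|\wedge^nG\|=s_1(G)\cdots s_n(G)$.

\subsection{Perturbations and resonances}\label{s:res}
Fix a cutoff $\chi$ with small support, equal to $1$ near $0$. At the pair of points $\exp_o(\pm v/2)$, $v\in T_oX$, the kernel of $\Op(q)$ is defined to be
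\[
\chi(|v|)\,(2\pi h)^{-2}\int_{T_o^*X}e^{i\langle v,\xi\rangle/h}q(o,\xi)\,d\xi .
\]
It is smooth, Hermitian and compactly supported. Conversely, let $\cB\Subset X_0$ be a small ball. Every self-adjoint operator with kernel ${\mathcal K}\in\CIc(\cB\times\cB)$ is exactly $\Op(q)$, where $q\in\cQ$ is given by
\begin{equation}\label{eq:symbol}
q(o,\xi)=\int {\mathcal K}\big(\exp_o(v/2),\exp_o(-v/2)\big)e^{-i\langle v,\xi\rangle/h}\,dv .
\end{equation}

In a fixed neighbourhood of $0$, the resonances are the eigenvalues of the complex scaled operator \cite[\S4.5]{DZ}, whose resolvent we denote by $R(z)$. It agrees with the continued resolvent of $P$ on $\cB$. Since $\Op(q)$ is norm continuous in $q$, the count $N_q(\gamma,h)$ is lower semicontinuous in $q$. If $Q$ has finite rank and its kernel is supported in $\cB\times\cB$, the Gohberg--Sigal theory \cite[Appendix C]{DZ} gives
\begin{equation}\label{eq:GS}
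\operatorname{ord}_z\det(I+QR(\bullet))=\operatorname{mult}_z(P+Q)-\operatorname{mult}_z(P).
\end{equation}

\subsection{Horseshoes}\label{s:horse}
Assume \eqref{eq:dyn}. Then $K$ is a locally maximal hyperbolic set, and it lies over $X_0$. Let $I$ be a compact interval centred at $0$ and let $\delta>0$. A \emph{horseshoe} consists of symplectic coordinates $(s,x;\sigma,\xi)$, in which $p=\sigma$, near a box
\[
\{|s|\le6\delta,\ \sigma=0,\ (x,\xi)\in I^2\}
\]
lying over a small ball $\cB$, together with functions $\phi_0,\dots,\phi_\kappa$, smooth near $I^2$, which satisfy (H1)--(H3) below.

\smallskip\noindent
(H1) $\nabla\phi_\iota$ maps $I^2$ into its interior. The second derivatives of $\phi_\iota$ are bounded by $1/4$, and $\partial_x\partial_\eta\phi_\iota\ne0$. The map
\[
F_\iota:(\partial_\eta\phi_\iota(x,\eta),\eta)\longmapsto(x,\partial_x\phi_\iota(x,\eta)),\qquad(x,\eta)\in I^2,
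\]
is induced on $\{s=\sigma=0\}$ by the flow. Its transit time $\tau_\iota(x,\eta)$ varies by less than $\delta/4$.

\smallskip
Each $\omega\in\{0,\dots,\kappa\}^\ZZ$ then determines a unique sequence $\rho_j(\omega)\in I^2$ with $\rho_{j+1}=F_{\omega_j}(\rho_j)$. Let $\Lambda$ be the set of the points $\rho_0(\omega)$. Those with a given past $(\omega_j)_{j<0}$ lie on an unstable curve, which is a graph over $x\in I$. Those with a given future $(\omega_j)_{j\ge0}$ lie on a stable curve, which is a graph over $\xi\in I$.

\smallskip\noindent
(H2) Unstable curves with different pasts are disjoint, and so are stable curves with different futures.

\smallskip\noindent
(H3) The trajectory from $\rho_0(\omega)$ to $\rho_1(\omega)$ does not meet $\Lambda$ in between.

\smallskip
By (H2) and compactness, unstable curves whose pasts end in different letters are a fixed distance apart, and similarly for stable curves. The maps $F_\iota^{\pm1}$ are Lipschitz, and therefore
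\begin{equation}\label{eq:sep}
\begin{gathered}
\text{curves whose pasts (or futures) differ within $n$ letters}\\
\text{of the present are at distance at least }e^{-Cn}.
\end{gathered}
\end{equation}
On the other hand, $|\rho_0(\omega)-\rho_0(\omega')|\le Ce^{-n/C}$ if $\omega$ and $\omega'$ agree on $[-n,n]$.

Call $\psi$ \emph{admissible} if $\psi'(I)\subset I$ and $|\psi''|\le1/2$. With $\cv$ denoting the critical value, put
\[
\psi^\iota(x)=\cv_{y,\eta}\big(\phi_\iota(x,\eta)-y\eta+\psi(y)\big).
\]
The critical point $y=g(x)$ solves $y=\partial_\eta\phi_\iota(x,\psi'(y))$, and
\begin{equation}\label{eq:g}
g'=\frac{\partial_x\partial_\eta\phi_\iota}{1-\psi''\,\partial_\eta^2\phi_\iota},\qquad 0<|g'|\le\tfrac27 .
\end{equation}
The function $\psi^\iota$ is admissible, and the graph of its derivative is the image under $F_\iota$ of the graph of $\psi'$. Iterating along a word $\bc$ gives a function $\psi^\bc$ and a contraction $g_\bc$. Two trajectories which follow $\bc$, and the slopes of admissible curves along them, are exponentially close away from the two ends. This gives bounded distortion: there are numbers $\sL(\bc),\sT(\bc)\ge0$, additive under concatenation up to $\Oo(1)$, such that for all admissible $\psi$,
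\[
|g_\bc'|\asymp e^{-\sL(\bc)},\qquad\text{transit time along }\bc=\sT(\bc)+\Oo(1).
\]

\begin{lem}\label{l:horse}
Let $\mu$ be ergodic, $0<d<\cH(\mu)/\lambda(\mu)$ and $2\gamma_1>\lambda(\mu)-\cH(\mu)$. There are a horseshoe, $c_0>0$ and an integer $\ell_0$ with the following property. For every large multiple $\ell$ of $\ell_0$ there are $\cA\subset\{1,\dots,\kappa\}^\ell$ and $\st,\sll\asymp\ell$ such that
\begin{gather}
\sT(\bs)=\st+\Oo(1),\qquad\sL(\bs)=\sll+\Oo(1)\qquad\text{for all }\bs\in\cA,\notag\\
(d+c_0)\sll\le\log|\cA|\le\sll,\qquad 2\gamma_1\st+\log|\cA|-\sll\ge2c_0\ell .\label{eq:alph}
\end{gather}
\end{lem}

\begin{proof}
By Bowen's theorem \cite{Bo}, the flow on $K$ has a section $\Sigma$, made of finitely many transversal discs, such that the return map on $K\cap\Sigma$ is conjugate to a transitive subshift of finite type. The measure induced by $\mu$ has no atoms, so its support contains a non-periodic point. Centre the coordinates at this point, with $\{s=\sigma=0\}\subset\Sigma$, and with the unstable and stable directions as the $x$ and $\xi$ axes. Fix $\delta$, then $I$ small compared with $\delta$, and then a cylinder ${\mathcal C}$ about the point, small compared with $I$.

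After recoding, ${\mathcal C}$ is a single state of the subshift. The words describing first returns to ${\mathcal C}$ can therefore be concatenated freely. There are infinitely many of them, since ${\mathcal C}$ misses some periodic orbit. They are all long, since the centre is not periodic. The graph transform \cite[\S6.2]{KH}, applied along the orbit segment, gives (H1) for each of them, with $\tau_\iota$ varying by $\Oo(|I|)$. Local invariant curves which meet coincide, and different sequences code different points, which gives (H2). Condition (H3) holds because we use first returns.

Let $\epsilon>0$. By the Shannon--McMillan--Breiman and Birkhoff theorems there are, for arbitrarily large $t$, at least $e^{(\cH-\epsilon)t}$ loops from ${\mathcal C}$ to ${\mathcal C}$ with $|\sT-t|\le\epsilon t$ and $|\sL-\lambda t|\le\epsilon t$. A proportion at least $1/(Ct)$ of them consist of the same number $\ell_0$ of first return words, and we keep these. Call the first return words which occur in them $1,\dots,\kappa$, and call any other one $0$.

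Now concatenate $\ell/\ell_0$ loops. On a proportion at least $1/(C\ell^2)$ of the resulting words, both $\sT$ and $\sL$ are constant up to $1$. Let $\cA$ consist of these, discarding some if necessary so that $\log|\cA|\le\sll$. Since $\cH\le\lambda$, the ratios $\log|\cA|/\st$ and $\sll/\st$ are at least $\cH-\Oo(\epsilon)$ and equal to $\lambda+\Oo(\epsilon)$, respectively, when $t$ and then $\ell$ are large. This gives \eqref{eq:alph}.
\end{proof}

\subsection{Actions}
Let $\{\xi=\psi_\emptyset'(x)\}$ and $\{x=\varphi_\emptyset'(\xi)\}$ be the unstable and stable curves of the zero sequence. For finite words put
\[
\psi_\bl=(\psi_\emptyset)^\bl,\qquad
\varphi_{\iota\br}(\eta)=\cv_{x,\xi}\big(\phi_\iota(x,\eta)-x\xi+\varphi_\br(\xi)\big).
\]
These functions generate the unstable curve of the past $\cdots00\,\bl$ and the stable curve of the future $\br\,00\cdots$. Their derivatives of each positive order are bounded independently of the words \cite[\S6.2]{KH}. The action
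\[
S(\bl\br)=\cv_{x,\xi}\big(\psi_\bl(x)-x\xi+\varphi_\br(\xi)\big)
\]
depends only on the word $\bl\br$, and not on where it is cut.

\begin{lem}\label{l:twist}
Suppose that $\bl,\bl'$ end in different letters and that $\br,\br'$ begin with different letters. Then for any word $\bc$,
\[
|S(\bl\bc\br)-S(\bl\bc\br')-S(\bl'\bc\br)+S(\bl'\bc\br')|\ge e^{-\sL(\bc)}/C .
\]
\end{lem}

\begin{proof}
The functions $\psi_t=t\psi_\bl+(1-t)\psi_{\bl'}$, $0\le t\le1$, are admissible. Let $g_t$ be the contraction associated with $\psi_t$ and $\bc$. Let $x_t(\br)$ be the $x$ coordinate of the point where the graph of $(\psi_t^\bc)'$ meets the stable curve of $\br$. Differentiating the critical value of $\psi_t^\bc(x)-x\xi+\varphi_\br(\xi)$ in $t$ gives $(\psi_\bl-\psi_{\bl'})(g_t(x_t(\br)))$. Hence the expression in the lemma is the modulus of
\[
\int_0^1\int_{g_t(x_t(\br'))}^{g_t(x_t(\br))}(\psi_\bl'-\psi_{\bl'}')(y)\,dy\,dt .
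\]
By \eqref{eq:sep}, both the integrand and $x_t(\br)-x_t(\br')$ have constant sign and modulus at least $1/C$. Also $g_t'$ has constant sign and $|g_t'|\asymp e^{-\sL(\bc)}$.
\end{proof}

\section{From Taylor coefficients of the resolvent to resonances}\label{s:taylor}

This section uses no dynamics. Fix $0<\alpha<r<r'$. Let $E_\pm:\CC^N\to\CIc(\cB)$ have norm at most $1$ as maps into $L^2$, and put
\begin{equation}\label{eq:G}
\begin{gathered}
G(w)=E_+^*R\big(h(i\alpha+rw)\big)E_-=\sum_{m\ge0}G_mw^m,\\
G_m=(rh)^mE_+^*(P-i\alpha h)^{-m-1}E_- .
\end{gathered}
\end{equation}

\begin{prop}\label{p:feed}
There is $C=C(\alpha,r,r')$ such that the following holds for any $q\in\cQ$ and small $h$. Suppose that $\|\wedge^{N_0}G_m\|\ge(e\sss)^{N_0}$, where $\sss\ge C/h$. Then there is a matrix $Y$ with $\|Y\|\le C/\sss$ such that
\[
P+E_-YE_+^*+E_+Y^*E_-^*
\]
has at least $N_0/(C(m+1))$ resonances in $D(i\alpha h,r'h)$.
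\end{prop}

\begin{proof}
We identify $z$ with $w$. Choose $r_1$ in the middle third of $(1,r'/r)$ so that $P$ has no resonance on $|w|=r_1$. Let $b$ be the Blaschke product of the disc $|w|<r_1$ whose zeros are the resonances of $P$. By \eqref{eq:GS}, $b\det(I+YG)$ is holomorphic in the disc for every matrix $Y$. Expanding in $Y$, we see that $b$ times any minor of $G$ is holomorphic. Put
\[
\Theta(w)=\log|b(w)|+\sum_j\log^+\big(s_j(G(w))/\sss\big).
\]

\emph{Step 1.} We claim that
\begin{equation}\label{eq:Theta}
\max_{|w|=1}\Theta(w)\ge\log|b(0)|+\frac{N_0}{m+1}.
\end{equation}
For $|\varsigma|\le1$, let ${\mathcal G}(\varsigma)$ be the matrix of multiplication by $G(w)/\sss$ on $\CC^N[w]/(w^{m+1}-\varsigma)$, in the basis $1,w,\dots,w^m$. It is meromorphic in $\varsigma$ and holomorphic near $0$. For $\varsigma\ne0$, evaluation at the roots $w_0,\dots,w_m$ of $w^{m+1}=\varsigma$ conjugates it to $\bigoplus_lG(w_l)/\sss$. The conjugation is locally holomorphic, and it is unitary when $|\varsigma|=1$. A minor of this direct sum is zero or a product of minors of the summands. Hence
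\[
\prod_{l=0}^mb(w_l)\cdot\wedge^{N_0}{\mathcal G}(\varsigma)
\]
is holomorphic on the closed unit disc, and on the unit circle its norm is at most $\exp\sum_l\Theta(w_l)$. The matrix ${\mathcal G}(0)$ contains $G_m/\sss$ as a corner block, so the norm at $\varsigma=0$ is at least $|b(0)|^{m+1}e^{N_0}$. The maximum principle gives \eqref{eq:Theta}.

\emph{Step 2.} Choose $w_*$ on the unit circle, not a resonance, with
\[
\Theta(w_*)\ge\log|b(0)|+\frac{N_0}{2(m+1)} .
\]
Let $n$ be the number of singular values of $G(w_*)$ larger than $\sss$, and let $C_0$ be a large constant. The singular value decomposition gives $Y_0$, of rank $n$ and norm at most $C_0/\sss$, such that the non-zero eigenvalues of $Y_0G(w_*)$ are $C_0s_j(G(w_*))/\sss$, $j\le n$. Write $E_-Y_0E_+^*=Q_1+iQ_2$ with $Q_1,Q_2$ self-adjoint, and put
\[
Q_t=t_1Q_1+t_2Q_2,\qquad f(w,t)=\det\big(I+Q_tR(h(i\alpha+rw))\big).
\]
As $Q_t$ has rank at most $2n$, the function $f$ is a polynomial in $t$ of degree at most $2n$.

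We have $\frac12\int_{-1}^1\log|t-a|\,dt\ge\log(1+|a|)-C$ for all $a\in\CC$. Applying this to linear factors, one variable at a time, we find an absolute constant $C_1$ such that
\[
v(w):=\EE\log|f(w,t)|+C_1n\ge\log|f(w,t')|\qquad\text{whenever }|t_1'|,|t_2'|\le1 .
\]
Here $\EE$ is the average over $t\in[-1,1]^2$. The choice $t'=0$ gives $v\ge0$. The choice $t'=(1,i)$ gives
\[
v(w_*)+\log|b(w_*)|\ge n\log C_0+\Theta(w_*).
\]
The function $v+\log|b|$ is subharmonic, and on $|w|=r_1$ it equals $v\ge0$. If $\langle v\rangle$ is its mean over that circle, Poisson's inequality gives
\begin{equation}\label{eq:mean}
C_2\langle v\rangle\ge n\log C_0+\log|b(0)|+\frac{N_0}{2(m+1)},\qquad C_2=\frac{r_1+1}{r_1-1}.
\end{equation}

\emph{Step 3.} By \eqref{eq:GS}, the zeros $w_j(t)$ of $bf(\bullet,t)$ are the resonances of $P+Q_t$. Since $\sss\ge C/h$ we have $\|Q_t\|\le\alpha h$, and so $|f(0,t)|\le2^{2n}$. Jensen's formula and \eqref{eq:mean} yield
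\[
\EE\sum_{|w_j(t)|<r_1}\log\frac{r_1}{|w_j(t)|}\ \ge\ \langle v\rangle-\log|b(0)|-(C_1+2)n\ \ge\ \frac{N_0}{2C_2(m+1)},
\]
provided that $\log C_0\ge C_2(C_1+2)$. In the last step we used $\log|b(0)|\le0$ and $C_2\ge1$. For real $t$ the operator $P+Q_t$ is self-adjoint, so $|w_j(t)|\ge\alpha/r$, and each term of the sum is at most $\log(r'/\alpha)$. Hence some $t\in[-1,1]^2$ gives the required number of resonances.
\end{proof}

The next lemma allows us to check the hypothesis of the proposition for an operator with absorption. Let $A_1,A_2$ be bounded and self-adjoint, with $A_2\ge0$. For $\Im\varsigma\le0$, let $G_m(\varsigma)$ be given by the second line of \eqref{eq:G}, with $P+A_1+\varsigma A_2$ in place of $P$.

\begin{lem}\label{l:undamp}
Suppose that $m=\Oo(\log(1/h))$ and that $s_{N_0}(G_m(-i))\ge e^2\sss\ge1$. If $h$ is small, there is a real $\varsigma$, $|\varsigma|\le\log^2(1/h)$, with $\|\wedge^{N_0}G_m(\varsigma)\|\ge(e\sss)^{N_0}$.
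\end{lem}

\begin{proof}
Put $L=\log(1/h)$. For $\Im\varsigma\le0$ we have $\|G_m(\varsigma)\|\le(r/\alpha)^m/(\alpha h)\le e^{CL}$. Thus $u(\varsigma)=\log\|\wedge^{N_0}G_m(\varsigma)\|-CLN_0$ is subharmonic and non-positive, and $u(-i)\ge-CLN_0$. Seen from $-i$, the interval $[-L^2,L^2]$ has harmonic measure at least $1-L^{-2}$. Hence the maximum of $u$ on this interval is at least $u(-i)/(1-L^{-2})\ge u(-i)-N_0$.
\end{proof}

\section{The resolvent of an operator with absorption}\label{s:abs}

We fix $P$ satisfying \eqref{eq:dyn}, the horseshoe of Lemma \ref{l:horse}, and $\alpha>0$, and we put $r=\gamma_1+\alpha$. We also fix a small $\epsilon>0$ and a large $M$. The asymptotic parameter is $h_0\to0$, and $h$ ranges over $[h_0/2,h_0]$. All combinatorial choices depend on $h_0$ only.

We write $h^{o(1)}$ for a positive quantity whose logarithm is $o(\log(1/h))$, uniformly in all words and phases. A symbol is \emph{tame} if each of its derivatives is bounded by some $h^{o(1)}$. Tame symbols belong to $S_{\delta'}$ for every $\delta'>0$.

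\subsection{Selected words}
Take $\cA$ from Lemma \ref{l:horse} with $\ell\asymp\log^{2/3}(1/h_0)$, and put
\begin{equation}\label{eq:param}
k=\Big\lfloor\frac{(1-2\epsilon)\log(1/h_0)}{\sll}\Big\rfloor,\qquad
J=2k+\Big\lceil\frac{M\log(1/h_0)}{\ell}\Big\rceil .
\end{equation}
Then $k,J\asymp\ell^{1/2}$ and $e^{\Oo(\ell)}=h^{o(1)}$. The \emph{selected words} are
\[
\bu=(0^1\bs_1)(0^2\bs_2)\cdots(0^J\bs_J),\qquad\bs_j\in\cA ,
\]
where $0^j$ is a run of $j$ zeros. These runs serve as a clock; their total length is $\Oo(\ell)$. We call $0^j\bs_j$ the $j$-th block. We write $\bu=\ba\bw\bb$, where $\ba$ consists of the first $k$ blocks and $\bb$ of the last $k$. The numbers of choices for $\ba$ (or $\bb$) and for $\bw$ are
\[
N=|\cA|^k\le h_0^{-1+2\epsilon},\qquad N_1=|\cA|^{J-2k}.
\]

Let $n_-$ and $n_+=n_-+n$ be the positions of the first letters of $\bw$ and of $\bb$. Note that $n=\Oo(\log(1/h))$. A \emph{window} $\be$ is a subword of length $4\ell+1$ of a selected word, centred at a position in $[n_-,n_+]$. We denote its central letter by $\iota(\be)$ and put
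\[
\Lambda_\be=\{\rho_0(\omega):\omega|_{[-2\ell,2\ell]}=\be\}.
\]
We say that $\be'$ \emph{follows} $\be$ if the first $4\ell$ letters of $\be'$ are the last $4\ell$ letters of $\be$.

Any $2\ell$ consecutive letters of a window contain a complete run $0^j$ together with both of its neighbours, so they determine the position. Also, each block of $\bw$ lies inside the window centred at its first letter. Now consider chains of windows in which each follows the previous one. Positions increase by one along a chain, so a chain has at most $n+1$ terms. Moreover:
\begin{equation}\label{eq:chains}
\parbox{0.86\textwidth}{the chains whose first window has the end of $\ba$ as its past, and whose last window has the beginning of $\bb$ as its future, are exactly the sequences $\be_0,\dots,\be_n$ of windows of the selected words $\ba\bw\bb$.}
\end{equation}

Choose phases $\vartheta(j,\bs)\in[0,2\pi)$ for $k<j\le J-k$ and $\bs\in\cA$. Put $\vartheta_\be=\vartheta(j,\bs)$ if $\be$ is centred at the first letter of such a block $0^j\bs$, and $\vartheta_\be=0$ otherwise. Along the chain of $\ba\bw\bb$ these add up to
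\[
\vartheta(\bw)=\sum_{k<j\le J-k}\vartheta(j,\bs_j).
\]

\subsection{The perturbation}
By (H3), there is a neighbourhood $\cV$ of $\Lambda$ in the interior of $I^2$ with the following property: between two consecutive returns, trajectories starting near $\Lambda$ avoid the part of the box over $\overline\cV$. Fix a smaller neighbourhood $\cV_0\Subset\cV$ of $\Lambda$.

Put $\varrho=e^{-C\ell}$, with $C$ so large that the distances in \eqref{eq:sep}, for $2\ell+1$ letters, are much larger than $\varrho$. Choose tame functions $\chi_\be,\chi_*$ on $T^*\RR$, with values in $[0,1]$, as follows. The function $\chi_\be$ equals $1$ within $3\varrho$ of $\Lambda_\be$ and is supported within $4\varrho$ of it. The function $\chi_*\in\CIc(\cV)$ vanishes within $\varrho$ of $\bigcup_\be\Lambda_\be$, and equals $1$ at the points of $\cV_0$ at distance at least $2\varrho$ from this union. On $L^2(\RR_x)$ define
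\[
B_1=\sum_\be\vartheta_\be\chi_\be^w,\qquad B_2=\log^2(1/h_0)\,(\chi_*^w)^2,\qquad\Pi_\be=\chi_\be^we^{-B_2}.
\]

For $0\le t\le1$, the contractions $e^{-itB_1}$ and $e^{-tB_2}$ are pseudodifferential operators with tame symbols, modulo $\Oo(h^\infty)$. To see this, solve the evolution equation for the symbol to any order and estimate the remainder by Duhamel's formula. Each term in the symbol of $e^{-B_2}$ contains the factor $\exp(-\log^2(1/h_0)\chi_*^2)$, which is $\Oo(h^\infty)$ where $\chi_*=1$. So $\Pi_\be$ is microlocalized within $2\varrho$ of $\Lambda_\be$. Up to $h^{1-o(1)}$ times a tame symbol, its symbol is
\[
\pi_\be=\chi_\be\exp(-\log^2(1/h_0)\chi_*^2),\qquad0\le\pi_\be\le1,\qquad\pi_\be|_{\Lambda_\be}=1 .
\]
Within $3\varrho$ of $\Lambda_\be$ the symbol of $B_1$ is the constant $\vartheta_\be$. Thus, on functions microlocalized in $\cV_0$,
\begin{equation}\label{eq:Xi}
\Xi:=e^{-iB_1}e^{-B_2}=\sum_\be e^{-i\vartheta_\be}\Pi_\be+\Oo(h^\infty).
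\end{equation}

By the normal form theorem (\cite{SZ1}, \cite[Chapter 12]{Zw1}) there is a compactly microlocalized Fourier integral operator $U:L^2(\RR^2_{s,x})\to\CIc(\cB)$, with a compactly supported kernel, which is microlocally unitary near the box and satisfies $PU=UhD_s$ there. The symbol of $P$ has an expansion in powers of $h$, and so does that of $U$.

Fix $\beta_1,\dots,\beta_5\in\CIc(\RR;[0,\infty))$ of integral one, with $\beta_j$ supported in $|s-j\delta|<\delta/4$. Put
\begin{equation}\label{eq:A}
A_1=hU\beta_3(s)B_1U^*,\qquad A_2=hU\beta_2(s)B_2U^*\ge0,\qquad\widetilde P=P+A_1-iA_2 .
\end{equation}
With $\chi_0\in\CIc(\cV_0)$ equal to $1$ near $\Lambda$, define the Lagrangian states
\begin{align*}
u_\ba(x)&=\chi_0(x,\psi_\ba'(x))e^{i\psi_\ba(x)/h},\\
v_\bb(x)&=(2\pi h)^{-1/2}\int e^{i(x\xi-\varphi_\bb(\xi))/h}\chi_0(\varphi_\bb'(\xi),\xi)\,d\xi .
\end{align*}
Let $E_-$ have the columns $hU(\beta_1\otimes u_\ba)$, and let $E_+$ have the columns $hU(\beta_4\otimes v_\bb)$. Their norms are $\Oo(h\sqrt N)$, and hence at most $1$.

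\subsection{Reduction to a sum over words}
Put $T_\iota=\tau_\iota(0,0)-4\delta$. In time $T_\iota$, the flow along the branch $\iota$ takes $\supp\beta_5$ into $\delta/2<s<3\delta/2$. For $\zeta\in\CC$ define the monodromy operator
\[
\cM_\iota(\zeta)f=\int e^{-i\zeta s}\Big(U^*e^{-iT_\iota(P-h\zeta)/h}U\big(\beta_5e^{i\zeta\bullet}\otimes f\big)\Big)(s,\bullet)\,ds ,
\]
which is entire in $\zeta$. After adding a constant to $\phi_\iota$, we have, microlocally in the interior of the domain of $F_\iota$ and locally uniformly in $\zeta$,
\begin{equation}\label{eq:M}
\cM_\iota(\zeta)f(x)=\frac1{2\pi h}\iint e^{i(\phi_\iota(x,\eta)-y\eta)/h}\big({\mathsf m}_\iota e^{i\zeta\tau_\iota}+\Oo(h)\big)f(y)\,dy\,d\eta .
\end{equation}
Here ${\mathsf m}_\iota(x,\eta)$ is independent of $h$, $|{\mathsf m}_\iota|=|\partial_x\partial_\eta\phi_\iota|^{1/2}$, and the error is $h$ times a symbol with bounded derivatives.

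Indeed, $U^*e^{-iT_\iota P/h}U$ is a microlocally unitary Fourier integral operator which commutes with $hD_s$. It therefore has a generating function $s\sigma+\phi(x,\eta,\sigma)$, where $\phi=\phi_\iota$ and $\partial_\sigma\phi=\tau_\iota-T_\iota$ at $\sigma=0$, and its leading amplitude is independent of $s$. Apply it to $\beta\otimes f$ with $\beta\in\CIc(\RR)$, rescale $\sigma$ by $h$, and expand at $\sigma=0$. The result has the form \eqref{eq:M} with the amplitude ${\mathsf m}_\iota\beta(s+\tau_\iota-T_\iota)+\Oo(h)$. Taking $\beta=\beta_5e^{i\zeta\bullet}$ and integrating in $s$ gives \eqref{eq:M}.

For a selected word $\bu=\ba\bw\bb$ with windows $\be_0,\dots,\be_n$, put
\[
Z_\bu(\zeta)=\big\langle\Pi_{\be_n}\cM_{\iota(\be_{n-1})}\Pi_{\be_{n-1}}\cdots\cM_{\iota(\be_0)}\Pi_{\be_0}u_\ba,\,v_\bb\big\rangle .
\]
This is an entire function of $\zeta$, independent of $\vartheta$.

\begin{lem}\label{l:sum}
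Let $\widehat\beta(\zeta)=\iint e^{i\zeta(s-s')}\beta_4(s)\beta_1(s')\,ds\,ds'$. Locally uniformly in $\Im\zeta>0$,
\[
\big(E_+^*(\widetilde P-h\zeta)^{-1}E_-\big)_{\bb\ba}=ih\,\widehat\beta(\zeta)\sum_\bw e^{-i\vartheta(\bw)}Z_{\ba\bw\bb}(\zeta)+\Oo(h^\infty).
\]
\end{lem}

\begin{proof}
All equalities are modulo $\Oo(h^\infty)$. Let ${\mathsf f}(s,x)$ be supported in $0<s<3\delta/2$ and microlocalized in $\{\sigma=0,\ (x,\xi)\in\cV_0\}$, and put $f=\int e^{-i\zeta s}{\mathsf f}(s,\bullet)\,ds$. With $b_j(s)=\int_{-\infty}^s\beta_j$, define
\[
u^{\rm in}(s,\bullet)=\frac ih\,e^{i\zeta s}(1-b_5(s))\,e^{-ib_3(s)B_1}e^{-b_2(s)B_2}\int_{-\infty}^se^{-i\zeta s'}{\mathsf f}(s',\bullet)\,ds' .
\]
This function is microlocalized in the box, and differentiation gives
\[
(\widetilde P-h\zeta)Uu^{\rm in}=U{\mathsf f}-U\big(\beta_5e^{i\zeta\bullet}\otimes\Xi f\big).
\]
On the support of $\beta_4$ we have $u^{\rm in}=(i/h)e^{i\zeta s}\Xi f$. Next put
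\[
u^{\rm out}=\frac ih\sum_\be e^{-i\vartheta_\be}\int_0^{T_{\iota(\be)}}e^{-it(P-h\zeta)/h}U\big(\beta_5e^{i\zeta\bullet}\otimes\Pi_\be f\big)\,dt .
\]
By the choice of $\cV$ and $T_\iota$, this function is annihilated by $A_1$, $A_2$ and $E_+^*$. Using \eqref{eq:Xi} we get
\[
(\widetilde P-h\zeta)(Uu^{\rm in}+u^{\rm out})=U{\mathsf f}-U{\mathsf f}' .
\]
Here ${\mathsf f}'$ has the same properties as ${\mathsf f}$, and the corresponding function of $x$ is
\[
f'=\sum_\be e^{-i\vartheta_\be}\cM_{\iota(\be)}(\zeta)\Pi_\be f .
\]
The terms with a given $\iota(\be)$ add up to $\cM_\iota\Xi f$ with a fixed cutoff inserted between $\cM_\iota$ and $\Xi$. Hence the maps $f\mapsto{\mathsf f}'$ and $f\mapsto f'$ are uniformly bounded.

We iterate, starting from ${\mathsf f}=\beta_1\otimes u_\ba$. By \eqref{eq:M} and the choice of $\varrho$, we have $\Pi_{\be'}\cM_{\iota(\be)}\Pi_\be=0$ unless $\be'$ follows $\be$. So the source vanishes after at most $n+2$ steps. The errors remain $\Oo(h^\infty)$, since both $C^n$ and the number of chains are bounded by powers of $1/h$. As $\|(\widetilde P-h\zeta)^{-1}\|\le1/(h\Im\zeta)$, the sum of the approximate solutions equals $(\widetilde P-h\zeta)^{-1}U(\beta_1\otimes u_\ba)$.

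Finally we pair with $U(\beta_4\otimes v_\bb)$. By \eqref{eq:sep}, $\Pi_\be u_\ba=0$ unless the past of $\be$ is the end of $\ba$, and $\Pi_\be^*v_\bb=0$ unless the future of $\be$ is the beginning of $\bb$. The chains which remain are described by \eqref{eq:chains}.
\end{proof}

\subsection{Asymptotics of a single term}

\begin{lem}\label{l:wkb}
Locally uniformly in $\zeta\in\CC$, and uniformly in $\bu=\ba\bw\bb$,
\[
Z_\bu(\zeta)=h^{1/2}a_\bu\,e^{iS(\bu)/h+i\zeta T_\bu}\big(1+\Oo(h^{1-\epsilon/2})\big).
\]
Here $a_\bu$ and $T_\bu$ are independent of $h$ and $\zeta$, $|a_\bu|\asymp e^{-\sL(\bw)/2}$, and $T_\bu=\sT(\bw)+\Oo(1)$.
\end{lem}

\begin{proof}
Let $\psi_j$ be obtained from $\psi_\ba$ by the first $j$ letters of $\bw$, and let $g_j$ be the contraction in the step from $\psi_j$ to $\psi_{j+1}$. Let $(x_j,\xi_j)\in\Lambda_{\be_j}$ be the point at position $n_-+j$ on the orbit of the sequence $\cdots00\,\bu\,00\cdots$. Then $g_j(x_{j+1})=x_j$.

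Write $\iota=\iota(\be_j)$. Stationary phase in \eqref{eq:M} gives, for every $l_0$,
\[
\cM_\iota\Pi_{\be_j}\big(ae^{i\psi_j/h}\big)=e^{i\psi_{j+1}/h}\sum_{l<l_0}h^l{\mathcal L}_{j,l}\,a+\Oo_{L^2}\big(h^{l_0-1}\|a\|_{C^{2l_0+4}}\big).
\]
Here ${\mathcal L}_{j,l}$ is a differential operator of order at most $2l$ with tame coefficients, followed by composition with $g_j$. The leading operator is ${\mathcal L}_{j,0}\,a=c_j\cdot(a\circ g_j)$, where
\[
c_j={\mathsf m}_\iota e^{i\zeta\tau_\iota}\,|1-\psi_j''\,\partial_\eta^2\phi_\iota|^{-1/2}\,\pi_{\be_j}
\]
is evaluated at the critical point. By \eqref{eq:g}, $|c_j|=|g_j'|^{1/2}|e^{i\zeta\tau_\iota}|\,\pi_{\be_j}$.

Put $\lambda_j=c_j(x_{j+1})$. The factor $\pi_{\be_j}$ equals $1$ at this point, so $|\lambda_j|\asymp1$. The support of $c_j$ has diameter $\Oo(e^{-\ell/C})$, and therefore $\sup|c_j|\le|\lambda_j|(1+\Oo(e^{-\ell/C}))$. Let $\epsilon'=\epsilon/10$, and use the norms
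\[
\|a\|_{(p)}=\sum_{p'\le p}h^{\epsilon'p'}\sup|\partial^{p'}a| .
\]
We have $|g_j'|\le1$, and in these norms any derivative which falls on a tame coefficient gains $h^{\epsilon'-o(1)}$. Hence
\[
\|{\mathcal L}_{j,0}a\|_{(p)}\le|\lambda_j|\big(1+\Oo(e^{-\ell/C})\big)\|a\|_{(p)},\qquad
\|{\mathcal L}_{j,l}a\|_{(p)}\le Ch^{-3l\epsilon'}\|a\|_{(p+2l)} .
\]

Since $ne^{-\ell/C}\to0$, the coefficient of $h^l$ after $j\le n$ steps is bounded in each of these norms by $C_{l,p}(nh^{-3\epsilon'})^l|\lambda_0\cdots\lambda_{j-1}|$. If we truncate at the order $l_0$, each step creates an error $\Oo_{L^2}(h^{l_0/2-C})$, with $C$ independent of $l_0$. The later steps multiply this error by at most $C^n\le h^{-C'}$, while $|\lambda_0\cdots\lambda_{n-1}|\ge h^{C'}$. So the truncation errors are negligible when $l_0$ is large.

The last factor $\Pi_{\be_n}$ is treated in the same way, with the phase $x\eta$. The pairing with $v_\bb$ is one more application of stationary phase, with critical point $(x_n,\xi_n)$ and critical value $S(\bu)$. Its leading term is
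\[
(2\pi h)^{1/2}e^{iS(\bu)/h}\,|1-\psi_n''(x_n)\varphi_\bb''(\xi_n)|^{-1/2}\,\lambda_0\cdots\lambda_{n-1},
\]
and the relative error is $\Oo(h^{1-4\epsilon'})$. The product of the $\lambda_j$ is $e^{i\zeta T_\bu}$, where $T_\bu$ is the transit time, times a number of modulus $|g_\bw'(x_n)|^{1/2}$ which is independent of $h$ and $\zeta$.
\end{proof}

We now put $T=(J-2k)\st$ and $m=\lfloor rT\rfloor=\Oo(\log(1/h))$. Let $\widetilde G_m$ be the coefficient \eqref{eq:G} for $\widetilde P$.

\begin{prop}\label{p:coef}
We have
\[
\widetilde G_m=h^{3/2}e^{(J-2k)(\gamma_1\st-\sll/2)}\,\Gamma+\Oo(h^\infty),
\]
where
\[
\Gamma_{\bb\ba}=\sum_{\bu=\ba\bw\bb}c_\bu\big(1+\varepsilon_\bu(h)\big)e^{iS(\bu)/h-i\vartheta(\bw)} .
\]
The numbers $c_\bu$ are independent of $h$ and $\vartheta$, and $|c_\bu|=h^{o(1)}$. The errors $\varepsilon_\bu(h)=\Oo(h^{1-\epsilon})$ are independent of $\vartheta$.
\end{prop}

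\begin{proof}
Put $\zeta=i\alpha+rw$ in Lemma \ref{l:sum}. By Cauchy's estimate on $|w|=\alpha/(2r)$, the remainder contributes $\Oo(h^\infty(2r/\alpha)^m)=\Oo(h^\infty)$ to the $m$-th coefficient.

We have $T_\bu=T+\Oo(\ell)$ and $\sL(\bw)=(J-2k)\sll+\Oo(\ell)$. The $m$-th coefficient of $\widehat\beta(\zeta)e^{i\zeta T_\bu}$ is
\[
i^m\iint e^{-\alpha t}\frac{(rt)^m}{m!}\Big|_{t=T_\bu+s-s'}\beta_4(s)\beta_1(s')\,ds\,ds' .
\]
The integrand is non-negative, and by Stirling's formula the integral equals $e^{\gamma_1T}h^{o(1)}$. By Cauchy's estimate on $|w|=1$, the error in Lemma \ref{l:wkb} changes this by at most $h^{1-\epsilon/2}e^{\gamma_1T}h^{o(1)}$.
\end{proof}

\section{Lower bounds for singular values}\label{s:sv}

\begin{prop}\label{p:sv}
There are $h\in[h_0/2,h_0]$ and phases $\vartheta$ for which $\Gamma$ has at least $Nh^{o(1)}$ singular values larger than $(NN_1)^{1/2}h^{o(1)}$.
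\end{prop}

\begin{proof}
Let the $\vartheta(j,\bs)$ be independent and uniformly distributed. Let $h_0/h$ be independent of them, with a fixed smooth density supported in $[1,2]$. The factors $e^{-i\vartheta(\bw)}$ are orthonormal, so
\begin{equation}\label{eq:second}
\EE\tr\Gamma^*\Gamma=N^2N_1h_0^{o(1)} .
\end{equation}
We claim that
\begin{equation}\label{eq:fourth}
\EE\tr(\Gamma^*\Gamma)^2\le N^3N_1^2h_0^{o(1)} .
\end{equation}
Assume this for the moment, and let $Y$ be a uniformly chosen eigenvalue of $\Gamma^*\Gamma/(NN_1)$. Then $\EE Y=h_0^{o(1)}$ and $\EE Y^2\le h_0^{o(1)}$. By the Paley--Zygmund inequality, $Y\ge\EE Y/2$ with probability at least $h_0^{o(1)}$, and the proposition follows.

To prove \eqref{eq:fourth} we write
\[
\tr(\Gamma^*\Gamma)^2=\sum\Gamma_{\bb\ba}\overline{\Gamma_{\bb\ba'}}\,\Gamma_{\bb'\ba'}\overline{\Gamma_{\bb'\ba}} ,
\]
and expand the four factors as sums over selected words $\bu^1,\bu^2,\bu^3,\bu^4$. A term survives the average over $\vartheta$ only if, for each $j$, the $j$-th blocks of $\bu^2,\bu^4$ are those of $\bu^1,\bu^3$ in some order. In that case there is a set ${\mathcal S}\subset\{k+1,\dots,J\}$, containing the last $k$ indices, such that $(\bu^4,\bu^2)$ is obtained from $(\bu^1,\bu^3)$ by exchanging the blocks with indices in ${\mathcal S}$. There are at most $2^J=h_0^{o(1)}$ such sets, and there are $N^4N_1^2$ pairs $(\bu^1,\bu^3)$.

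Put
\[
\Phi=S(\bu^1)-S(\bu^4)+S(\bu^3)-S(\bu^2).
\]
If $|\Phi|>h_0^{1-\epsilon}$, the average of $e^{i\Phi/h}$ is $\Oo(h_0^\infty)$. The errors $\varepsilon_\bu$ contribute at most $N^4N_1^2h_0^{1-\epsilon+o(1)}$ in total, and this is acceptable because $N\le h_0^{-1+2\epsilon}$. It remains to show that, for each ${\mathcal S}$,
\begin{equation}\label{eq:prop}
\text{the proportion of pairs with $|\Phi|\le h_0^{1-\epsilon}$ is at most $(J+1)/N$.}
\end{equation}

If $\bu^1=\bu^4$ then $\bb=\bb'$, and such pairs have proportion at most $1/N$. Otherwise, let $j>k$ be the first block in which $\bu^1$ and $\bu^4$ differ. Write $\bu^1=\bl\br$ and $\bu^4=\bl\br'$, where $\bl$ consists of the first $j-1$ blocks. Fix $j$, $\bu^3$ and $\br$. These data determine $\br'$. They also determine $\bu^2$, since $\bu^2$ agrees with $\bu^3$ in the first $j-1$ blocks. So, as a function of $\bl$,
\[
\Phi=S(\bl\br)-S(\bl\br')+\text{const}.
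\]

Suppose that $\bl$ and $\bl'$ both give $|\Phi|\le h_0^{1-\epsilon}$, and that they differ in one of the blocks $j-k,\dots,j-1$. Let $\bc$ be the longest common ending of $\bl,\bl'$, followed by the longest common beginning of $\br,\br'$. This word lies within the blocks $j-k,\dots,j$, so $\sL(\bc)\le k\sll+\Oo(\ell)$. Lemma \ref{l:twist} and \eqref{eq:param} give
\[
2h_0^{1-\epsilon}\ge e^{-\sL(\bc)}/C\ge h_0^{1-2\epsilon+o(1)},
\]
which is false for small $h_0$. Hence those $k$ blocks of $\bl$ are determined by the fixed data. Each value of $j$ therefore contributes a proportion at most $1/N$, and \eqref{eq:prop} follows.
\end{proof}

\section{Proof of the main result}

We first combine the preceding sections into an approximation statement.

\begin{prop}\label{p:dense}
Suppose that $q$ satisfies \eqref{eq:dyn}, and let $\mu$ be an ergodic measure on $K$. Let $0<d<\cH(\mu)/\lambda(\mu)$ and $2\gamma>\lambda(\mu)-\cH(\mu)$, and let ${\mathcal U}$ be a neighbourhood of $q$ in $\cQ$. For every small $h_0$ there are $h\in[h_0/2,h_0]$ and $q'\in{\mathcal U}$ with $N_{q'}(\gamma,h)>h^{-d}$.
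\end{prop}

\begin{proof}
Choose $\gamma_1$ with $(\lambda(\mu)-\cH(\mu))/2<\gamma_1<\gamma$, and put
\[
\alpha=(\gamma-\gamma_1)/3,\qquad r=\gamma_1+\alpha,\qquad r'=r+\alpha .
\]
Then $D(i\alpha h,r'h)\subset D(0,\gamma h)$. Apply Lemma \ref{l:horse}, and choose $\epsilon$ so that $d':=(d+c_0)(1-2\epsilon)>d$. The constant $M$ will be chosen last.

Take $h$ and $\vartheta$ from Proposition \ref{p:sv}. By Proposition \ref{p:coef}, \eqref{eq:alph} and \eqref{eq:param}, there is $N_0\ge h^{-d'+o(1)}$ with
\[
s_{N_0}(\widetilde G_m)\ge h^{3/2+o(1)}\exp\Big(\tfrac12(J-2k)\big(2\gamma_1\st-\sll+\log|\cA|\big)\Big)\ge e^2h^{2-c_0M}.
\]
Put $\sss=h^{2-c_0M}$. Lemma \ref{l:undamp} gives a real $\varsigma$, $|\varsigma|\le\log^2(1/h)$, such that the self-adjoint operator $P+A_1+\varsigma A_2$ satisfies the hypothesis of Proposition \ref{p:feed}. That proposition gives a self-adjoint $Q$ such that $P+A_1+\varsigma A_2+Q$ has at least
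\[
\frac{N_0}{C(m+1)}>h^{-d}
\]
resonances in $D(0,\gamma h)$.

By \eqref{eq:symbol}, $A_1+\varsigma A_2=\Op(q_1)$ and $Q=\Op(q_2)$ with $q_1,q_2\in\cQ$. By \eqref{eq:A} and Egorov's theorem, $A_1+\varsigma A_2$ is $h$ times a compactly microlocalized pseudodifferential operator with a tame symbol. So every seminorm of $q_1$ is $\Oo(h^{1/2})$.

Next, $Q=UQ'U^*$ with $\|Q'\|=\Oo(1/\sss)$, and $U$ maps $L^2$ to $C^j$ with norm $\Oo(h^{-j-1})$. So any given seminorm of $q_2$ is $\Oo(h^{c_0M-C})$, where $C$ depends on the seminorm but not on $M$. Only finitely many seminorms are needed to define a ball about $q$ inside ${\mathcal U}$. If we choose $M$ large, and then $h_0$ small, we get $q'=q+q_1+q_2\in{\mathcal U}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
For rational $\gamma,d>0$ and large integers $j$, let
\[
{\mathcal U}_{\gamma,d,j}=\{q\in\cQ:N_q(\gamma,h)>h^{-d}\text{ for some }h<1/j\}.
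\]
This set is open by \S\ref{s:res}, so its boundary is closed and nowhere dense. Let ${\mathcal R}$ be the complement of the union of these countably many boundaries. It is a dense $G_\delta$ set by Baire's theorem.

Let $q\in{\mathcal R}$ and $\mu$ be as in the theorem. Take rational $\gamma>(\lambda(\mu)-\cH(\mu))/2$ and $0<d<\cH(\mu)/\lambda(\mu)$. By Proposition \ref{p:dense}, $q$ lies in the closure of ${\mathcal U}_{\gamma,d,j}$ for every $j$. It is not on the boundary, so it lies in the set itself. Hence $\nu_q(\gamma)\ge d$. As $\nu_q$ is non-decreasing, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
For a transitive, locally maximal hyperbolic set of a three dimensional flow, the Hausdorff and Minkowski dimensions both equal $1+t_u+t_s$ \cite{PS}. Here $t_u$ is the zero of the pressure of $-t$ times the unstable expansion rate, and $t_s$ is defined in the same way for the reversed flow. Our flow preserves volume, so $t_u=t_s=\nu_0$. By the variational principle, $\nu_0=\max_\mu\cH(\mu)/\lambda(\mu)$, and the maximum is attained at the ergodic equilibrium state $\mu_*$.

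We have $\nu_0>0$ because $K$ has positive entropy. We have $\nu_0<1$ because $K$ is not an attractor, so that the pressure at $t=1$ is negative \cite{BR}. Finally, $\lambda(\mu_*)-\cH(\mu_*)=(1-\nu_0)\lambda(\mu_*)$. Theorem \ref{t:1} with $\mu=\mu_*$ gives $\nu_q(\gamma)\ge\nu_0$ in the stated range of $\gamma$, and \eqref{eq:upper} is the opposite inequality.
\end{proof}

\end{document}
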